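\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The limit of the stable embedding tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
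The stable embedding tower approximates $\Sigma^\infty_+\Emb(M,N)$ using the suspension spectra of configuration spaces of $N$. The known convergence theorems for it require $N$ to have more than twice the dimension of $M$. We study the limit whenever $N$ is simply connected and the codimension is at least three. At each prime the limit is the completed suspension spectrum of a profinite space which contains the completion of every component of $\Emb(M,N)$. We deduce that the tower separates isotopy classes, that it detects all of the homology of each component, and that it converges if and only if it converges rationally.

For Euclidean targets we make this criterion explicit throughout the metastable range. For $\Emb(S^m,\R^n)$ we do so in every codimension at least three. This tower converges if $2n\geq 3m+4$ and, apart from one borderline family, diverges otherwise.
\end{abstract}
\maketitle

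\section{Introduction}

Let $M$ and $N$ be compact smooth manifolds of dimensions $m\geq 1$ and $n$, and let $\Emb(M,N)$ be the space of embeddings which are prescribed near $\partial M$. Manifold calculus approximates this space by restricting embeddings to unions of at most $k$ disks \cite{weiss99}. By the theorem of Goodwillie, Klein and Weiss, the approximations $T_k\Emb(M,N)$ converge to $\Emb(M,N)$ when $n-m\geq 3$ \cite{GW,GK}.

Applying the same construction to a presheaf of suspension spectra gives the \emph{stable embedding tower}
\[\Sigma^\infty_+\Emb(M,N)\longrightarrow \cdots\longrightarrow \cT_2\longrightarrow\cT_1\longrightarrow\cT_0,\qquad \cT_k=T_k\big(\Sigma^\infty_+\Emb(-,N)\big)(M).\]
This tower is linear, and therefore much more accessible than the unstable one. Its stages are spectra of maps between truncated right modules over the framed disks operad \cite{BW}. Malin proved that its layers depend only on the relative tangential homotopy type of $N$ \cite{malin}, following a related result of Arone on the orthogonal tower \cite{arone}. Its rational form underlies the calculations of Arone--Lambrechts--Voli\'c and Arone--Turchin \cite{ALV,AT}. For classical knots, Voli\'c showed that it contains the rational Vassiliev invariants \cite{volic}, and Moriya recently identified the last page of its spectral sequence with that of Vassiliev over every field \cite{moriya}.

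To turn such information into statements about embeddings, one has to know what the tower converges to. The basic result is due to Weiss \cite{weiss04}. He proved that the stable tower for the fiber of embeddings over immersions converges when $n\geq 2m+2$. In smaller codimension his theorem applies only after $\Emb(M,N)$ is replaced by its fiber over a sufficiently high stage of the unstable tower. The bound reflects a real feature of the layers. Configurations of $k$ pairs of points contribute to the $2k$th layer in degree $k(n-2m-1)$. For $n\leq 2m$ these degrees tend to $-\infty$, so the limit cannot be found by estimating the connectivity of the layers.

The first half of this paper shows that, at every prime, all of the contributions in negative degrees cancel, and identifies what remains. We write $\Emb(M,N)_e$ for the component of an embedding $e$.

\begin{thm}\label{thm:limit}
Let $N$ be simply connected and $n-m\geq 3$. For each prime $p$, the $p$-completion of $\lim_k\cT_k$ is the completed suspension spectrum of a $p$-profinite space $\bY_p$. The component of $\bY_p$ determined by an embedding $e$ is the $p$-profinite completion of $\Emb(M,N)_e$. Moreover:
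\begin{enumerate}
\item The groups $H^*=\colim_k H^*(\cT_k;\F_p)$ form a ring which vanishes in negative degrees, and every embedding $e$ determines an isomorphism
\[H^*\otimes_{H^0}\F_p\cong H^*(\Emb(M,N)_e;\F_p).\]
\item The tower converges after $p$-completion if and only if the map
\[H_0(\Emb(M,N);\F_p)\to\lim_k H_0(\cT_k;\F_p)\]
is bijective.
\item Two embeddings with the same image in $H_0(\cT_k;\Z)$ for all $k$ are isotopic.
\item For every embedding $e$ and every bounded below spectrum $E$ of finite type, the map $E_*(\Emb(M,N)_e)\to\pi_*\lim_k(E\wedge\cT_k)$ is injective.
\end{enumerate}
\end{thm}

Parts (3) and (4) answer, in codimension at least three, the analogue of Vassiliev's question whether finite type classes detect everything. The description of the $p$-complete limit by $\bY_p$ holds for all $M$ and $N$ (Theorem \ref{thm:prime}). Only the comparison with embeddings uses the hypotheses.

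We say that the tower \emph{converges with coefficients in $E$} if the map
\[E\wedge\Emb(M,N)_+\to\lim_k(E\wedge\cT_k)\]
is an equivalence. We say that it \emph{converges} if this holds for the sphere spectrum. Combining the primes, we find that convergence is decided by rational homology.

\begin{thm}\label{thm:rational}
Let $N$ be simply connected and $n-m\geq 3$. The following are equivalent.
\begin{enumerate}
\item The stable embedding tower converges.
\item It converges with coefficients in $H\Q$.
\item It converges with coefficients in every bounded below spectrum.
\end{enumerate}
\end{thm}

The second half of the paper applies this to Euclidean targets. Let $B_2(M)$ be the space of unordered pairs of distinct points of $M$. Let $\Q^w$ be the local system on it on which exchanging the two points acts by $(-1)^n$.

\begin{thm}\label{thm:metastable}
Let $2n\geq 3m+4$, and let $M$ be a closed manifold which embeds in $\R^n$. The stable tower of $\Emb(M,\R^n)$ converges if and only if $\Emb(M,\R^n)$ is connected and $H^q(B_2(M);\Q^w)=0$ for all $q\geq n-1$. In particular, it converges if $M$ is $r$-connected, $r\geq 0$, and $n\geq 2m-r+1$.
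\end{thm}

For spheres we can treat every codimension at least three. The threshold turns out to be $\frac32 m$ rather than $2m$.

\begin{thm}\label{thm:spheres}
Let $n-m\geq 3$. The stable tower of $\Emb(S^m,\R^n)$ converges if $2n\geq 3m+4$. If $2n=3m+2$ and $n-m$ is even, it converges if and only if all embeddings $S^m\to\R^n$ are isotopic. In all other cases it diverges.
\end{thm}

We also find that the mod $2$ homology of the tower is a complete obstruction to the existence of embeddings in the metastable range.

\begin{cor}\label{cor:exist}
Let $M$ be closed, with $m\geq 2$ and $2n\geq 3m+3$. Then $M$ embeds in $\R^n$ if and only if $H_0(\cT_k;\F_2)\to H_0(\cT_0;\F_2)=\F_2$ is surjective for every $k$.
\end{cor}

The proofs use the multiplication on cochains in place of connectivity estimates. The dual of the tower is a colimit of cochain algebras, and this colimit may be formed in commutative algebras. Mod $p$ cochains take all limits of $p$-profinite spaces to such colimits. This last principle is not new. It goes back to Dwyer's work on the Eilenberg--Moore spectral sequence \cite{dwyer}, and it appears in the work of Bousfield, Shipley, Morel and Mandell on cosimplicial spaces, mapping spaces and $p$-adic homotopy theory \cite{bousfield,shipley,morel,mandell}. We use the formulation of Lurie \cite{DAG}. The arguments which combine the primes are modeled on Sullivan's Hasse principle and arithmetic square \cite{sullivan}. The rational groups in Section \ref{sec:model} are close relatives of the graph complexes of \cite{AT,FTW}, although we do not use those papers.

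\section{Polynomial presheaves}

In this section we recall what we need from manifold calculus, and we show that the colimits which occur in it commute with tensor products. We work with $\infty$-categories, so all limits, colimits and tensor products are derived. Complexes are graded cohomologically, and ``algebra'' means $E_\infty$-algebra. A space or spectrum has \emph{finite type} if it is bounded below and its integral homology groups are finitely generated. Simply connected spaces are nonempty and connected. The component of a point $x\in X$ is $X_x$. The ordered and unordered configuration spaces are $\Conf_k(-)$ and $B_k(-)$.

Let $\cO$ be the poset of open subsets of $M$ which contain $\partial M$. Let $\cO_k\subset\cO$ consist of the disjoint unions of an open collar of $\partial M$ and at most $k$ open disks, and let $\cO_\infty=\bigcup_k\cO_k$.

\begin{dfn}
A presheaf on $\cO_\infty$ is \emph{good} if it inverts isotopy equivalences. A presheaf on $\cO$ is good if it also takes unions of increasing sequences to limits. For $0\leq k\leq\infty$ and $V\in\cO$ we put
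\[T_kG(V)=\lim_{U\in\cO_k,\ U\subset V}G(U).\]
A presheaf $P$ on $\cO$ is \emph{polynomial of degree $\leq k$} if, for every $V\in\cO$ and all pairwise disjoint closed subsets $Z_0,\dots,Z_k\subset V$ missing $\partial M$, the cube $S\mapsto P(V-Z_S)$ is cartesian. Here $Z_S=\bigcup_{i\in S}Z_i$.
\end{dfn}

\begin{thm}[Weiss {\cite[Sections 3--10]{weiss99}}]\label{thm:weiss}
Let $G$ be a good presheaf on $\cO_\infty$ with values in a complete $\infty$-category, and let $k<\infty$.
\begin{enumerate}
\item $T_kG$ is good, is polynomial of degree $\leq k$, and agrees with $G$ on $\cO_k$.
\item If $P$ is a good presheaf on $\cO$ which is polynomial of degree $\leq k$, then $P\simeq T_lP$ for $k\leq l\leq\infty$.
\item Suppose $M$ is closed and $G$ takes values in spectra. The fiber of $T_kG(M)\to T_{k-1}G(M)$ is the spectrum of compactly supported sections of a local system on $B_k(M)$. Its value at a configuration is the total fiber of the cube obtained by evaluating $G$ on small disks around the subsets of that configuration.
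\end{enumerate}
\end{thm}

Weiss works with presheaves of spaces. The statements above follow by applying the functors $\Map(X,-)$. The next lemma is the induction in the proof of \cite[Theorem 5.1]{weiss99}.

\begin{lem}\label{lem:handle}
Let $P$ be a presheaf on $\cO$ which inverts isotopy equivalences and is polynomial of degree $\leq k$. Suppose a class of objects is closed under equivalences and finite limits and contains $P(U)$ for all $U\in\cO_k$. Then it contains $P(M)$.
\end{lem}

\begin{proof}
We show that it contains $P(V)$ whenever $V$ is the interior in $M$ of a compact submanifold built from a collar by attaching handles. We use induction on the highest index $q$ and on the number of handles of that index. If $q>0$, let $Z_0,\dots,Z_k$ be parallel cocores of the last $q$-handle. For $S\neq\emptyset$, the set $V-Z_S$ is isotopy equivalent to one with fewer $q$-handles and none of higher index. Since $P(V)$ is the limit of these $P(V-Z_S)$, it lies in the class. If $q=0$ and there are more than $k$ disks, take the $Z_i$ to be disks of $V$.
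\end{proof}

Applied to the arrow category, the lemma shows that $G\mapsto T_kG(M)$ commutes with every functor that preserves finite limits.

Fix a field $K$. We call a covariant functor $L$ on $\cO_\infty$ good if it inverts isotopy equivalences. If $L$ takes values in complexes over $K$, we write $\int L$ for its colimit. The next two results are a form of the siftedness of categories of disks \cite[Section 5.5.2]{HA}, \cite{AF}. We give a proof which allows boundary conditions. It adapts an argument of Goodwillie on multivariable functors \cite[Section 6]{calc3}.

\begin{lem}\label{lem:kunneth}
We have $\int K\simeq K$. For good $L$ and $L'$, the natural map $\int(L\otimes L')\to\int L\otimes\int L'$ is an equivalence.
\end{lem}

\begin{proof}
We apply Theorem \ref{thm:weiss} in the opposite of the category of complexes. Constant functors are polynomial of degree $0$, which gives the first claim.

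Let $L_k(V)$ be the colimit of $L$ over those $U\in\cO_k$ contained in $V$, and define $L'_k$ similarly. These functors are good and polynomial of degree $\leq k$. We claim that the good functor $L_k\otimes L_k'$ is polynomial of degree $\leq 2k$. Take $2k+1$ disjoint closed subsets $Z_i\subset V$. Every face of dimension at least $k+1$ of the cube $S\mapsto L_k(V-Z_S)$ is cocartesian, so this cube is left Kan extended from the subsets of cardinality at least $k+1$. It is therefore built by colimits and shifts from the cubes $R_T$ with $|T|\geq k+1$, where $R_T(S)$ is $K$ for $S\subset T$ and $0$ otherwise. The same holds for $L'_k$. Now $R_T\otimes R_{T'}=R_{T\cap T'}$, and this cube is cocartesian because $T\cap T'\neq\emptyset$. This proves the claim.

By Theorem \ref{thm:weiss}(2), the map $\int(L_k\otimes L'_k)\to L_k(M)\otimes L'_k(M)$ is an equivalence. Now pass to the colimit over $k$, using that $L_k(U)\simeq L(U)$ for $U\in\cO_k$.
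\end{proof}

\begin{prp}\label{prp:algebra}
If $L$ is a good functor from $\cO_\infty$ to $K$-algebras, then $\int L$ is the underlying complex of the colimit of $L$ in $K$-algebras.
\end{prp}

\begin{proof}
There is a natural map from the first complex to the second. Suppose $L=\Sym(W)$ is free on a good functor $W$. Then the map is
\[\bigoplus_{r\geq0}\Big(\int W^{\otimes r}\Big)_{h\Sigma_r}\longrightarrow\bigoplus_{r\geq0}\Big(\big(\int W\big)^{\otimes r}\Big)_{h\Sigma_r},\]
which is an equivalence by Lemma \ref{lem:kunneth}. A general $L$ is the realization of its bar resolution, whose terms are free on good functors. Both sides commute with realizations.
\end{proof}

\section{The stable tower and its cochains}

We will prove Theorems \ref{thm:limit} and \ref{thm:rational} for the following class of presheaves.

\begin{dfn}
A good presheaf of spaces $F$ on $\cO$ has \emph{finite type} if $F(U)$ has finite type for all $U\in\cO_\infty$. It is \emph{admissible} if, in addition, these spaces are simply connected and the connectivity of $F(M)\to T_kF(M)$ tends to infinity with $k$.
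\end{dfn}

\begin{prp}
The presheaf $\Emb(-,N)$ has finite type. It is admissible if $N$ is simply connected and $n-m\geq 3$.
\end{prp}

\begin{proof}
If $U$ has $k$ disks, then $\Emb(U,N)$ is equivalent to a bundle over the configuration space of $k$ points in the interior of $N$, with fiber $(O(n)/O(n-m))^k$. This is homotopy finite, and it is simply connected under the stated hypotheses. The map to $T_k\Emb(M,N)$ is $(k(n-m-2)+1-m)$-connected when $n-m\geq 3$ \cite{GW,GK}.
\end{proof}

The fiber of embeddings over a fixed immersion is also admissible, provided that $n-m\geq3$ and $N$ is connected with finite fundamental group. Its value on $k$ disks is the fiber of $\Conf_k(N)\to N^k$, which is simply connected and has finitely generated homotopy groups.

Let $F$ have finite type and put $\cT_k=T_k(\Sigma^\infty_+F)(M)$. By Lemma \ref{lem:handle}, the spectrum $\cT_k$ has finite type, and $E\wedge\cT_k\simeq T_k(E\wedge F_+)(M)$ for every spectrum $E$.

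\begin{dfn}
The \emph{cochain algebra} of the stable tower is $A_K=\int C^*(F;K)$.
\end{dfn}

By Proposition \ref{prp:algebra}, $A_K$ is the colimit in $K$-algebras of the $C^*(F(U);K)$ for $U\in\cO_\infty$. It comes with an algebra map to $C^*(F(M);K)$. Lemma \ref{lem:handle} gives $A_K\simeq\colim_kC^*(\cT_k;K)$. Since the groups $H_j(\cT_k;K)$ are finite dimensional, it follows that
\begin{equation}\label{eq:dual}
\pi_j\lim_k(HK\wedge\cT_k)\cong\lim_kH_j(\cT_k;K)\cong\Hom_K(H^jA_K,K).
\end{equation}

We will use the Eilenberg--Moore theorem in the following form \cite{dwyer,DAG}.

\begin{lem}\label{lem:EM}
Let $X\to Z\leftarrow Y$ be maps of spaces with $Z$ connected. Suppose that each $K$-cohomology group of the fiber of $Y\to Z$ is finite dimensional and has a nilpotent action of $\pi_1Z$. Then
\[C^*(X;K)\otimes_{C^*(Z;K)}C^*(Y;K)\simeq C^*(X\times_ZY;K).\]
\end{lem}

\begin{proof}
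For a local system $\mathcal L$ of complexes on $Z$, consider the map
\[C^*(X;K)\otimes_{C^*(Z;K)}C^*(Z;\mathcal L)\to C^*(X;\mathcal L).\]
It is an equivalence for $\mathcal L=K$, and hence for finite extensions of shifts of $K$. Let $\mathcal L$ be the cochains on the fibers of $Y\to Z$. Its truncations $\tau^{\leq i}\mathcal L$ are such extensions. The quotient $\mathcal L/\tau^{\leq i}\mathcal L$ is concentrated in degrees above $i$, and so are its cochains over $X$ and over $Z$. Thus the map for $\mathcal L$ is the colimit of the maps for its truncations.
\end{proof}

\section{The limit at a prime}

In this section we compute the $p$-complete limit of the stable tower for every presheaf of finite type. No hypothesis on the codimension or the fundamental group is needed.

A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of which are finite $p$-groups. Such spaces are closed under finite limits. A \emph{$p$-profinite space} $\bZ=\{Z_\alpha\}$ is a pro-object in $p$-finite spaces. These form a complete $\infty$-category. We put
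\[|\bZ|=\lim_\alpha Z_\alpha,\qquad C^*(\bZ)=\colim_\alpha C^*(Z_\alpha;\F_p),\qquad E[[\bZ]]=\lim_\alpha(E\wedge Z_{\alpha+})^\wedge_p.\]
When $E$ is the sphere spectrum, $E[[\bZ]]$ is the \emph{completed suspension spectrum}. We use the following standard facts \cite[Section 3]{DAG}, \cite[Appendix E]{SAG}, \cite{BK}.

\begin{enumerate}
\item[(P1)] The functor $|-|$ has a left adjoint $X\mapsto\widehat X$, and $C^*(\widehat X)\simeq C^*(X;\F_p)$.
\item[(P2)] The set of components and the homotopy groups of $|\bZ|$ are the limits of those of the $Z_\alpha$. A map of $p$-profinite spaces is an equivalence if it becomes one after applying $|-|$.
\item[(P3)] If $X$ is connected, nilpotent and of finite type, then $X\to|\widehat X|$ is the Bousfield--Kan $p$-completion $X\to X^\wedge_p$.
\end{enumerate}

A point $z\in|\bZ|$ selects a component of each $Z_\alpha$. These form a $p$-profinite space $\bZ_z$ with $|\bZ_z|=|\bZ|_z$. The ring $H^0(\bZ)$ consists of the locally constant $\F_p$-valued functions on the profinite set $\pi_0|\bZ|$. Evaluation at $z$ gives
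\begin{equation}\label{eq:stalk}
H^*(\bZ)\otimes_{H^0(\bZ)}\F_p\cong H^*(\bZ_z),
\end{equation}
since this holds for each $Z_\alpha$. If $E$ has finite type, the homotopy groups of $(E\wedge Z_{\alpha+})^\wedge_p$ are finitely generated $\Z_p$-modules. Higher derived limits of cofiltered systems of compact groups vanish, so in this case
\begin{equation}\label{eq:compact}
\pi_*E[[\bZ]]\cong\lim_\alpha\pi_*(E\wedge Z_{\alpha+})^\wedge_p.
\end{equation}

\begin{prp}[{Compare \cite{DAG}}]\label{prp:limits}
The functor $C^*$ takes all small limits of $p$-profinite spaces to colimits of $\F_p$-algebras.
\end{prp}

\begin{proof}
It takes cofiltered limits to filtered colimits by construction, so it suffices to treat finite limits of $p$-finite spaces. The point goes to the initial algebra. A pullback $X\times_ZY$ and the corresponding tensor product both decompose over the components of $Z$, so we may assume that $Z$ is connected. Then Lemma \ref{lem:EM} applies, because a finite $p$-group acts nilpotently on every finite dimensional $\F_p$-vector space.
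\end{proof}

\begin{thm}\label{thm:prime}
Let $F$ be a good presheaf of finite type, and let
\[\bY_p=\lim_{U\in\cO_\infty}\widehat{F(U)}.\]
Then $A_{\F_p}\simeq C^*(\bY_p)$ as algebras. For every bounded below spectrum $E$ we have
\[\big(\lim_kE\wedge\cT_k\big)^\wedge_p\simeq E[[\bY_p]].\]
Both equivalences are compatible with the canonical map $F(M)\to|\bY_p|$.
\end{thm}

\begin{proof}
By Proposition \ref{prp:algebra} and (P1), $A_{\F_p}$ is the colimit of the algebras $C^*(\widehat{F(U)})$. By Proposition \ref{prp:limits}, this colimit is $C^*(\bY_p)$.

For the second statement it suffices to show that the natural maps
\begin{equation}\label{eq:twomaps}
(E\wedge X_+)^\wedge_p\to E[[\widehat X]],\qquad E[[\bY_p]]\to\lim_{U\in\cO_\infty}E[[\widehat{F(U)}]]
\end{equation}
are equivalences, where $X$ is any space of finite type. All four terms are exact functors of $E$ with $p$-complete values. Each is a limit of spectra of the form $(E\wedge Z_+)^\wedge_p$, so each is the limit of its values on the Postnikov truncations of $E$. We may therefore assume that $E$ is an Eilenberg--MacLane spectrum. Equivalences of $p$-complete spectra are detected modulo $p$, so we may further assume that $E=HV$ for an $\F_p$-vector space $V$.

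For a space $Z$ of finite type, $HV\wedge Z_+\simeq\Hom(C^*(Z;\F_p),V)$. Hence $HV[[\bZ]]\simeq\Hom(C^*(\bZ),V)$. The two maps are now obtained by applying $\Hom(-,V)$ to the equivalence in (P1) and to the equivalence $A_{\F_p}\simeq C^*(\bY_p)$.
\end{proof}

\section{Components and their completions}

From now on $F$ is admissible. In this section we compare $F(M)$ with $\bY_p$ and prove Theorem \ref{thm:limit}. By (P3), the space $Y_p:=|\bY_p|$ is $T_\infty(F^\wedge_p)(M)$, where $F^\wedge_p$ is the objectwise completion of $F$ on $\cO_\infty$.

For a field $K$ of characteristic zero and a simply connected space $X$ of finite type, let $X_K$ be the space of $\Q$-algebra maps $C^*(X;\Q)\to K$. By the theory of minimal models \cite{BG}, $X_K$ is simply connected with $\pi_*X_K\cong\pi_*X\otimes K$, and the tautological map $X\to X_\Q$ is a rationalization. Proposition \ref{prp:algebra} gives
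\begin{equation}\label{eq:points}
T_\infty(F_K)(M)\simeq\Map_{\Q\text{-alg}}(A_\Q,K).
\end{equation}
We write $Y_0$ for this space when $K=\Q$.

\begin{dfn}
An \emph{arithmetic system} is a space $X$ with maps $X\to X^{(p)}$, one for each prime $p$ and one for $p=0$, such that:
\begin{enumerate}
\item $X$ has countably many components, each nilpotent and of finite type;
\item for every $x\in X$, the map $X_x\to X^{(p)}_x$ is a $p$-completion if $p>0$ and a rationalization if $p=0$;
\item the map $\pi_0X\to\prod_{p>0}\pi_0X^{(p)}$ is injective.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:arith}
Arithmetic systems are closed under finite limits.
\end{lem}

\begin{proof}
It suffices to consider a pullback $P=X\times_ZY$. By (1) and (3) for $X$ and $Y$, we may work over one component of $X$ and one of $Y$ at a time. So we may replace all spaces in the diagram by the relevant components.

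For connected nilpotent spaces of finite type, every component of the pullback is nilpotent and of finite type. Its completion and its rationalization are the corresponding components of the completed and rationalized pullbacks \cite{farjoun}, \cite[Chapters 4, 6 and 11]{MP}.

It remains to consider $\pi_0P$. This is the countable set of double cosets $H\backslash\Gamma/H'$, where $\Gamma=\pi_1Z$ and $H,H'$ are the images of $\pi_1X,\pi_1Y$. Likewise, $\pi_0P^{(p)}$ is the set of double cosets of the closures of $H$ and $H'$ in the pro-$p$ completion of $\Gamma$. Since $\Gamma$ is finitely generated and nilpotent, its profinite completion is the product of its pro-$p$ completions. Thus, if $g,g'\in\Gamma$ have the same image in every $\pi_0P^{(p)}$, then $g'$ lies in the profinite closure of $HgH'$. By a theorem of Lennox and Wilson, the product of two subgroups of a polycyclic group is closed in the profinite topology \cite{LW}. Applying this to $H$ and $gH'g^{-1}$ gives $g'\in HgH'$.
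\end{proof}

\begin{prp}\label{prp:components}
The maps $F(M)\to Y_p$, for $p$ prime or zero, form an arithmetic system. For every $e\in F(M)$ and every prime $p$, the map $\widehat{F(M)_e}\to(\bY_p)_e$ is an equivalence.
\end{prp}

\begin{proof}
By Lemmas \ref{lem:handle} and \ref{lem:arith}, the maps from $T_kF(M)$ to the spaces $T_k(F^\wedge_p)(M)$ and $T_k(F_\Q)(M)$ form an arithmetic system for each finite $k$. The maps $F(M)\to T_kF(M)$ become arbitrarily highly connected, so conditions (1) and (3) pass to $F(M)$.

For $i\geq1$, the groups $\pi_i(T_k(F^\wedge_p)(M),e)$ are the $p$-completions of the groups $\pi_i(T_kF(M),e)$. They are therefore constant for large $k$. By the Milnor sequence, the maps $(Y_p)_e\to T_k(F^\wedge_p)(M)_e$ become arbitrarily highly connected. So $(Y_p)_e$ is nilpotent, and $F(M)_e\to(Y_p)_e$ induces the $p$-completion on homotopy groups. The same argument applies to $Y_0$. This proves (2).

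By (2) and (P3), the map $\widehat{F(M)_e}\to(\bY_p)_e$ becomes an equivalence after applying $|-|$. It is an equivalence by (P2).
\end{proof}

\begin{prp}\label{prp:degreezero}
For a prime $p$, the following are equivalent.
\begin{enumerate}
\item[(a)] The map $\Sigma^\infty_+F(M)\to\lim_k\cT_k$ is an equivalence after $p$-completion.
\item[(b)] The map $H_0(F(M);\F_p)\to\lim_kH_0(\cT_k;\F_p)$ is bijective.
\item[(c)] The set $\pi_0F(M)$ is finite and maps bijectively to $\pi_0Y_p$.
\end{enumerate}
If they hold, then $F(M)$ has finite type and $A_{\F_p}\simeq C^*(F(M);\F_p)$.
\end{prp}

\begin{proof}
By \eqref{eq:dual} and Theorem \ref{thm:prime}, the target of the map in (b) is the dual of $H^0(\bY_p)$. By \eqref{eq:compact}, this dual is also $\pi_0E[[\bY_p]]$ for $E$ the mod $p$ Moore spectrum. So smashing (a) with the Moore spectrum and taking $\pi_0$ gives (b).

The source of the map in (b) is countable, and the dual of an infinite dimensional vector space is not. So (b) implies that $H^0(\bY_p)$ is finite dimensional, that is, that $\pi_0Y_p$ is finite. It then implies (c).

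Given (c), the space $F(M)$ has finite type. By Proposition \ref{prp:components} and (P2), the map $\widehat{F(M)}\to\bY_p$ is an equivalence. Theorem \ref{thm:prime} and \eqref{eq:twomaps} now give (a) and the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The description of the limit is Theorem \ref{thm:prime} together with Proposition \ref{prp:components}. We have $H^*=H^*(\bY_p)$, so (1) follows from \eqref{eq:stalk} and (P1). Part (2) is Proposition \ref{prp:degreezero}.

For (3), suppose $e$ and $e'$ lie in different components of $F(M)$. By Proposition \ref{prp:components}, they lie in different components of $Y_p$ for some prime $p$. Some element of $H^0(\bY_p)=\colim_kH^0(\cT_k;\F_p)$ takes different values on them. So they have different images in $H_0(\cT_k;\Z)$ for some $k$.

For (4), the group $E_j(F(M)_e)$ is finitely generated, so it injects into the product of its $p$-completions. By \eqref{eq:twomaps} and Proposition \ref{prp:components}, its $p$-completion is $\pi_jE[[(\bY_p)_e]]$. This injects into $\pi_jE[[\bY_p]]$ by \eqref{eq:compact}, since the inclusion of a component is split injective after stabilization. The resulting injection into $\prod_p\pi_jE[[\bY_p]]$ factors through $\pi_j\lim_k(E\wedge\cT_k)$ by Theorem \ref{thm:prime}.
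\end{proof}

\section{From rational convergence to convergence}

By Proposition \ref{prp:degreezero}, the only obstruction to convergence at a prime lies in the set $\pi_0Y_p$. In this section we show that rational convergence removes this obstruction at all primes.

\begin{lem}\label{lem:ratconv}
The tower converges with coefficients in $H\Q$ if and only if $\pi_0F(M)$ is finite and $A_\Q\to C^*(F(M);\Q)$ is an equivalence.
\end{lem}

\begin{proof}
By \eqref{eq:dual}, convergence means that $H_j(F(M);\Q)\to\Hom(H^jA_\Q,\Q)$ is bijective for all $j$. The source is countable by Proposition \ref{prp:components}, so this forces both sides to be finite dimensional. Conversely, both sides are finite dimensional under the stated conditions. In either case the claim follows by duality.
\end{proof}

\begin{lem}\label{lem:fracture}
For simply connected spaces $X$ of finite type there is a natural cartesian square
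\[\begin{tikzcd}
X\arrow[r]\arrow[d] & X^\wedge_p\arrow[d,"\theta"]\\
X[1/p]\arrow[r] & X_{\Q_p}
\end{tikzcd}\]
whose diagonal is the tautological map. Here $X[1/p]$ is the localization away from $p$.
\end{lem}

\begin{proof}
Consider the natural algebra maps
\[C^*(X;\Z)\to C^*(X;\Z_p)\xleftarrow{\ \simeq\ }C^*(X^\wedge_p;\Z_p)\to C^*(X^\wedge_p;\Q_p).\]
The composite extends over $C^*(X;\Z)\otimes\Q\simeq C^*(X;\Q)$, and we let $\theta$ be its adjoint. The restriction of $\theta$ to $X$ is the tautological map. Since $X_{\Q_p}$ is rational, this restriction extends canonically over $X[1/p]$, which gives the square.

We claim that $\theta$ induces the canonical map $\pi_iX\otimes\Z_p\to\pi_iX\otimes\Q_p$. For $X=K(\Z,i)$ this holds by construction, as one sees on the fundamental class. It follows for $X=S^i$ by naturality along $S^i\to K(\Z,i)$. It then follows in general, because $\pi_iX\otimes\Z_p$ is generated by the images of $\pi_iS^i\otimes\Z_p$ under maps $S^i\to X$.

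The sequence $0\to\Z\to\Z[1/p]\oplus\Z_p\to\Q_p\to0$ remains exact after tensoring with $\pi_iX$. Hence the square is cartesian.
\end{proof}

\begin{prp}\label{prp:allprimes}
If the tower converges with coefficients in $H\Q$, then the conditions of Proposition \ref{prp:degreezero} hold for every prime $p$.
\end{prp}

\begin{proof}
By Lemma \ref{lem:ratconv}, $A_\Q$ is the finite product of the cochain algebras of the components of $F(M)$. A map from this product to a field factors through exactly one factor. Each factor has a Sullivan model with generators in positive degrees, so its space of maps to $\Q_p$ is connected. By \eqref{eq:points}, the map $F(M)\to T_\infty(F_{\Q_p})(M)$ is therefore bijective on components.

Applying $T_\infty$ to Lemma \ref{lem:fracture} gives a cartesian square
\[\begin{tikzcd}
F(M)\arrow[r]\arrow[d] & Y_p\arrow[d]\\
T_\infty(F[1/p])(M)\arrow[r] & T_\infty(F_{\Q_p})(M)
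\end{tikzcd}\]
whose diagonal is bijective on components. It follows that the top map is injective on components and the bottom map is surjective on components. Since the square is cartesian, the top map is also surjective on components. This is condition (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Clearly (3) implies (1) and (2). Assume (1) or (2). In either case the conditions of Proposition \ref{prp:degreezero} hold at all primes. Thus $F(M)$ has finite type, and so does the cofiber $Q_k$ of $\Sigma^\infty_+F(M)\to\cT_k$. Put
\[D=\colim_kC^*(Q_k;\Z).\]
For $K=\Q$ or $\F_p$, the complex $D\otimes K$ is the fiber of $A_K\to C^*(F(M);K)$. So $D\otimes\F_p\simeq0$ for all $p$, and the cohomology of $D$ consists of rational vector spaces. By Lemma \ref{lem:ratconv}, condition (2) is equivalent to $D\simeq0$.

The spectra $Q_k$ have finite type. Hence, for every abelian group $\pi$ and every bounded below spectrum $E$,
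\[\lim_k(H\pi\wedge Q_k)\simeq\Hom_\Z(D,\pi),\qquad\lim_k(E\wedge Q_k)\simeq\lim_j\lim_k(\tau_{\leq j}E\wedge Q_k),\]
where $\Hom_\Z$ is derived. If $D\simeq0$, these formulas give (3).

Finally, $\Hom_\Z(D,\pi)\simeq0$ for finite $\pi$, because $D$ is rational. The positive stable stems are finite, so the formulas give $\lim_kQ_k\simeq\Hom_\Z(D,\Z)$. Since $\operatorname{Ext}(\Q,\Z)\neq0$, condition (1) forces $D\simeq0$.
\end{proof}

\section{A rational model for Euclidean targets}\label{sec:model}

In this section $M$ is closed, $F=\Emb(-,\R^n)$, and $c=n-m\geq3$. We fix an embedding $e$ of $M$, which makes $F$ a presheaf of pointed spaces. We will build $A_\Q$ by attaching cells and read off a criterion for convergence from their degrees.

Let $\xi=\Conf_2(M)\times_{\Sigma_2}\R^n$ be the vector bundle over $B_2(M)$ associated to the antipodal action. An embedding $f$ of $U$ determines a section of the sphere bundle $S(\xi)$ over $B_2(U)$, namely its Gauss map
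\[(x,y)\mapsto\frac{f(x)-f(y)}{|f(x)-f(y)|}.\]
The section given by $e$ identifies the fiberwise $(n-1)$st Postnikov truncation of $S(\xi)$ with the bundle of Eilenberg--MacLane spaces $K(\Z^w,n-1)$. So we have a map of pointed presheaves
\[F\to G:=\Omega^\infty X_1,\qquad X_1(U)=\Sigma^{n-1}C^*(B_2(U);\Z^w).\]
Let $\Phi$ be its fiber. For $U\in\cO_\infty$, each component of $B_2(U)$ is equivalent to a point or to $\R P^{m-1}$. Thus $G(U)$ is $(c-1)$-connected, and $\Phi(U)$ is simply connected and of finite type.

\begin{dfn}
Let $U$ be a union of $k\geq1$ disks. We write $\Pi_{j,k}\subset\pi_j\Phi(U)\otimes\Q$ for the intersection of the kernels of the $k$ maps which forget a disk. These groups form a local system on $B_k(M)$.
\end{dfn}

\begin{lem}\label{lem:cross}
The total fiber of the cube $\pi_j\Phi\otimes\Q$ on $k$ disks, formed in complexes, is $\Pi_{j,k}$. Moreover:
\begin{enumerate}
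\item $\Pi_{j,1}=0$ for $j<2c-1$. If $c$ is even and $m\geq2c-1$, then $\Pi_{2c-1,1}\neq0$.
\item For $k\geq2$, we have $\Pi_{j,k}=0$ unless $j=l(n-2)+1$ with $l\geq\max(2,k-1)$.
\item For $k\geq 3$ and $l=k-1$, the $\Sigma_{k-1}$-representation $\Pi_{j,k}$ is the multilinear part of the free graded Lie algebra on $k-1$ generators of degree $n-2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathrm{St}=O(n)/O(c)$. On $k$ disks, the map $F\to G$ is equivalent, compatibly with forgetting disks, to the product of $k$ copies of a map $\mathrm{St}\to G(\R^m)$ with the map
\[\Conf_k(\R^n)\to K(\Z,n-1)^{\binom k2}.\]
The latter is an isomorphism on $\pi_{n-1}$, so its fiber is the $(n-1)$-connected cover of $\Conf_k(\R^n)$. Forgetting a point and adding it back far away defines commuting idempotents on $\pi_j\Conf_k(\R^n)$. Thus the cube of homotopy groups is split, which proves the first statement.

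The fiber of $\Conf_k(\R^n)\to\Conf_{k-1}(\R^n)$ is a wedge of $k-1$ spheres $S^{n-1}$, and its homotopy groups inject. For $k\geq2$, it follows that $\bigoplus_j\Pi_{j,k}$ is the part of the free graded Lie algebra on these spheres which is spanned by the brackets of length at least two that involve every sphere. A bracket of length $l$ lies in $\pi_{l(n-2)+1}$. This proves (2) and (3).

The map $\mathrm{St}\to G(\R^m)$ factors through $\Map^{\Sigma_2}(S^{m-1},S^{n-1})$. The first factor is $(2c-1)$-connected by Haefliger--Hirsch \cite[Lemma 1.1]{HH}. The rational homotopy groups of the fiber of the second factor are $H^q(\R P^{m-1};\pi_{2n-3}S^{n-1}\otimes\Q)$. They lie in degrees $2n-3-q\geq2c-1$. This proves the first part of (1).

Suppose $c$ is even and $m\geq2c-1$. Then $\pi_{2c-1}\otimes\Q$ is zero for $SO(c)$ and nonzero for $SO(n)$, so it is nonzero for $\mathrm{St}$. For $G(\R^m)$ it is $H^{m-c}(\R P^{m-1};\Q^w)=0$. Hence $\Pi_{2c-1,1}\neq0$.
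\end{proof}

For $j\geq2$, let $X_j(U)$ be the Eilenberg--MacLane spectrum $\Sigma^jH\pi_j\Phi(U)$. For $j\geq1$, put $\fg_j=T_\infty(X_j\otimes\Q)(M)$. The presheaf $X_1$ is polynomial of degree $\leq2$, so
\begin{equation}\label{eq:g1}
\pi_d\fg_1=H^{n-1-d}(B_2(M);\Q^w).
\end{equation}
For $j\geq2$, Theorem \ref{thm:weiss}(3) and Lemma \ref{lem:cross} show that $\fg_j$ has a finite filtration. The $d$th homotopy group of its $k$th layer is
\begin{equation}\label{eq:gj}
H_c^{j-d}(B_k(M);\Pi_{j,k}).
\end{equation}
We call $d$ the \emph{degree} of the groups \eqref{eq:g1} and \eqref{eq:gj}. Since $B_k(M)$ has dimension $km$, a nonzero group \eqref{eq:gj} has $d\geq j-km$. By Lemma \ref{lem:cross}, this gives
\begin{equation}\label{eq:bounds}
d\geq\begin{cases}2c-1-m&\text{if }k=1,\\ 2c-3&\text{if }k=2,\\ (k-1)(c-2)+1-m&\text{if }k\geq3.\end{cases}
\end{equation}
All of these groups are finite dimensional. For fixed $d$, these inequalities bound $k$ and then $j$, so only finitely many of the groups are nonzero in each degree.

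\begin{prp}\label{prp:cells}
The augmented algebra $A_\Q$ is the colimit of a sequence $\Q=A_0\to A_1\to\cdots$ in which
\[A_j\simeq A_{j-1}\otimes_{\Sym(W_j[-1])}\Q,\]
where $W_j$ is a complex such that $H^dW_j$ is dual to $\pi_d\fg_j$.
\end{prp}

\begin{proof}
Let $P_0=*$, and let $F\to\cdots\to P_2\to P_1=G$ be the objectwise Moore--Postnikov tower on $\cO_\infty$. Then $P_j$ is naturally the fiber of a map $P_{j-1}\to\Omega^\infty\Sigma X_j$. For $j=1$ this is clear. For $j\geq2$ all spaces are simply connected, so by the relative Hurewicz theorem we may use the map to the $(j+1)$st Postnikov truncation of the cofiber of $P_j\to P_{j-1}$.

The rational cochain algebra of $\Omega^\infty\Sigma X_j(U)$ is naturally the free algebra on $C^*(X_j(U);\Q)[-1]$. By Lemma \ref{lem:EM}, the algebra $C^*(P_j(U);\Q)$ is obtained from $C^*(P_{j-1}(U);\Q)$ by pushing out along the augmentation of this free algebra. Also, $C^*(F(U);\Q)$ is the colimit over $j$ of the $C^*(P_j(U);\Q)$. Now take the colimit over $U$ in algebras, and put $A_j=\int C^*(P_j;\Q)$ and $W_j=\int C^*(X_j;\Q)$. The dual of $W_j$ is $\fg_j$, whose homotopy groups are finite dimensional.
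\end{proof}

\begin{lem}\label{lem:criterion}
\leavevmode
\begin{enumerate}
\item Suppose $\pi_d\fg_j=0$ for all $j$ and all $d\leq0$. Then the stable tower converges if and only if $F(M)$ is connected.
\item Suppose $\pi_d\fg_J\neq0$ for some $J$ and some $d\leq0$. Suppose also that $\pi_{d+1}\fg_j=0$ for $j<J$ and $\pi_{d-1}\fg_j=0$ for $j>J$. Then the stable tower diverges.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), Proposition \ref{prp:cells} presents $A_\Q$ as a Sullivan algebra whose generators have positive degree, with finitely many in each degree. Such an algebra has a connected realization, and it is equivalent to the rational cochains on its realization \cite[Theorem 10.1]{BG}. By \eqref{eq:points}, that realization is $Y_0$. By Proposition \ref{prp:components}, it is the rationalization of $F(M)_e$. So $A_\Q\simeq C^*(F(M)_e;\Q)$, and the claim follows from Lemma \ref{lem:ratconv} and Theorem \ref{thm:rational}.

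In case (2), consider the derived indecomposables of the augmented algebra $A_\Q$. They have an exhaustive increasing filtration with quotients $W_j$. The differentials in the associated spectral sequence lower $j$ and raise the degree by one. By hypothesis, $H^dW_J$ neither supports nor receives a differential. So the indecomposables have nonzero cohomology in degree $d\leq0$.

If the tower converged, Theorem \ref{thm:rational} and Lemma \ref{lem:ratconv} would identify $A_\Q$ with the finite product of the cochain algebras of the components of $F(M)$. Its indecomposables at $e$ would be those of $C^*(F(M)_e;\Q)$, and these lie in positive degrees.
\end{proof}

\section{Embeddings in Euclidean space}

We now combine Lemma \ref{lem:criterion} with Haefliger's classification theorems.

\begin{proof}[Proof of Theorem \ref{thm:metastable}]
The hypothesis says that $m\leq2c-4$, and in particular $c\geq3$. By \eqref{eq:bounds}, all of the groups \eqref{eq:gj} have positive degree. If $H^q(B_2(M);\Q^w)=0$ for all $q\geq n-1$, then the groups \eqref{eq:g1} also have positive degree, and Lemma \ref{lem:criterion}(1) applies. Otherwise Lemma \ref{lem:criterion}(2) applies with $J=1$.

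Now suppose that $M$ is $r$-connected and $n\geq2m-r+1$. By Haefliger's theorem, $M$ embeds in $\R^n$ and any two embeddings are isotopic \cite{hae61}. The group $H^q(B_2(M);\Q^w)$ is a summand of $H^q(\Conf_2(M);\Q)$. By duality, the latter is the $(2m-q)$th homology of $(M\times M,\Delta)$ with coefficients in the rational orientation system. This pair is $r$-connected, so the group vanishes for $q\geq2m-r$, and hence for $q\geq n-1$.
\end{proof}

\begin{lem}\label{lem:sphere}
Let $M=S^m$ with $m\geq3$. Among the groups \eqref{eq:g1} and \eqref{eq:gj}, only the following can be nonzero in degree at most $1$:
\begin{enumerate}
\item the groups $H^m(S^m;\Pi_{j,1})\cong\Pi_{j,1}$, in degree $j-m$;
\item the group with $k=3$ and $j=2n-3$ in degree $2c-3-m$, which is $\Q$ if $c$ is odd and $0$ if $c$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
We have $B_2(S^m)\simeq\R P^m$, so the groups \eqref{eq:g1} have degree at least $c-1\geq2$. For $k=1$, the remaining groups $H^0(S^m;\Pi_{j,1})$ have degree $j\geq2c-1$.

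Let $k\geq2$ and $j=l(n-2)+1$. By Poincar\'e duality, the group \eqref{eq:gj} is
\[H_i(B_k(S^m);\Pi_{j,k}\otimes\mathrm{sgn}^m),\qquad d=j-km+i.\]
The space $\Conf_k(S^m)$ is $(m-2)$-connected, so we need only consider $i=0$ and $i\geq m-1$. If $l\geq k$, then $d\geq k(c-2)+1\geq3$. If $l=k-1$, then $k\geq3$ and $d=(k-1)(c-2)+1-m+i$. This is at least $2$ when $i\geq m-1$.

In the remaining case $l=k-1$ and $i=0$, and the group is the space of $\Sigma_k$-coinvariants of $\Pi_{j,k}\otimes\mathrm{sgn}^m$. By Lemma \ref{lem:cross}(3), the $\Sigma_{k-1}$-coinvariants form the length $k-1$ part of the free graded Lie algebra on a single generator of degree $n-2+m$. This degree has the parity of $c$. So the coinvariants vanish for $k\geq4$, and for $k=3$ they are nonzero exactly when $c$ is odd. For $k=3$ the representation is one dimensional, so its $\Sigma_2$-coinvariants and $\Sigma_3$-coinvariants agree.
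\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
If $m\leq2c-4$, apply Theorem \ref{thm:metastable} with $r=m-1$. So assume $m\geq2c-3$. Then $m\geq3$ and Lemma \ref{lem:sphere} applies. The groups in part (1) of that lemma have degree at least $2c-1-m$.

Suppose $c$ is odd, and put $d=2c-3-m\leq0$. The group in part (2) is the only nonzero group of degree at most $d+1$. So the tower diverges, by Lemma \ref{lem:criterion}(2) with $J=2n-3$.

Suppose $c$ is even and $m\geq2c-1$. Put $J=2c-1$ and $d=J-m\leq0$. There are no nonzero groups of degree less than $d$. For $j<J$, only $\fg_1$ can be nonzero, and it lies in degrees at least $2$. The only layer of $\fg_J$ is the first one, so $\pi_d\fg_J\cong\Pi_{2c-1,1}$. This is nonzero by Lemma \ref{lem:cross}(1), so the tower diverges.

Finally, suppose $c$ is even and $m$ is $2c-3$ or $2c-2$. All groups have positive degree, so the tower converges if and only if $\Emb(S^m,\R^n)$ is connected. For $m=2c-3$ this space has two components, by Haefliger \cite{hae66}. The case $m=2c-2$ is the case $2n=3m+2$ of the statement.
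\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exist}]
The hypotheses imply $n-m\geq3$. An embedding gives classes in all of the groups $H_0(\cT_k;\F_2)$ which map to $1\in\F_2$.

Conversely, suppose all of the maps are surjective. Then $1\neq0$ in $H^0A_{\F_2}$, so $Y_2$ is nonempty by Theorem \ref{thm:prime}. Let $S'$ be the fiberwise $2$-completion of the sphere bundle $S(\xi)$ over $B_2(M)$. The space of sections of $S'$ over $B_2(U)$ is a limit of $H\F_2$-local spaces, so the Gauss map extends naturally over $F(U)^\wedge_2$. These section spaces form a good presheaf which is polynomial of degree $\leq2$. Applying $T_\infty$ to this extension shows that $S'$ has a section over $B_2(M)$.

Let $\gamma$ be the stable cohomotopy Euler class of $\xi$. It lies in the finitely generated group $\pi$ of stable sections of $S^\xi$ over $B_2(M)$, and it is represented by the second map in the fiberwise cofiber sequence
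\[\Sigma^\infty_+S(\xi)\to\Sigma^\infty S^0\to\Sigma^\infty S^\xi.\]
The section of $S'$ splits the first map after $2$-completion, so $\gamma$ vanishes in $\pi\otimes\Z_2$. The bundle $\xi$ is trivial on the double cover $\Conf_2(M)$, and pullback to this cover is injective after inverting $2$. So $\gamma$ also vanishes in $\pi[1/2]$, and therefore $\gamma=0$.

Since $\dim B_2(M)=2m<2(n-1)$, the class $\gamma$ is the complete obstruction to a section of $S(\xi)$ \cite[Section 2]{crabb}. Hence there is an equivariant map $\Conf_2(M)\to S^{n-1}$. For $2n\geq3m+3$, Haefliger's theorem produces an embedding from such a map \cite{hae63}.
\end{proof}

We end by noting that the hypothesis on $\pi_1N$ cannot be dropped from Theorem \ref{thm:limit}. Let $N$ be a compact acyclic manifold of dimension $n\geq4$ with nontrivial fundamental group. By induction over the Fadell--Neuwirth fibrations, the inclusion of a disk in $N$ induces homology isomorphisms on all framed configuration spaces. So $\Emb(S^1,N)$ has the same stable tower as $\Emb(S^1,\R^n)$. By Theorem \ref{thm:spheres}, this tower converges to the suspension spectrum of a connected space. It therefore does not distinguish a small circle in $N$ from an essential one.

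\end{document}
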